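\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Rev}{\operatorname{Rev}}
\newcommand{\pw}[1]{\llbracket #1\rrbracket}

\title{Additive Emulator Lower Bounds by a Multiscale Obstacle Product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $O(n)$-size emulators of $n$-node unweighted graphs require additive error $+\Omega(n^{0.152})$. The previous lower bound was $\Omega(n^{1/14})$ [Bodwin, Hoppenworth, Vassilevska Williams, Wein, Xu '24], and error $O(n^{0.191})$ is always achievable [Hoppenworth '24]. Thus we more than double the exponent of the lower bound and remove two thirds of the gap between the two exponents. The proof replaces the outer and inner graphs of the obstacle product by a hierarchy of scales, in which critical paths overlap heavily and a detour is penalized in proportion to how far its effects can spread. One of our tools also raises the hopbound lower bound for $O(n)$-size exact hopsets in unweighted graphs from $\Omega(n^{2/7})$ to $\Omega(n^{1/3})$.
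\end{abstract}

\section{Introduction}

When we need only the distances of a large graph, we may try to replace it by a sparse graph with nearly the same metric. The replacement is called a \emph{spanner} if it must be a subgraph, and an \emph{emulator} if it may use arbitrary weighted edges.

\begin{definition}[Additive Emulators]
Let $G$ be undirected and unweighted. A weighted graph $H$ on $V(G)$ is an \emph{emulator with additive error $\beta$} if $\dist_G(v,v')\le \dist_H(v,v')\le \dist_G(v,v')+\beta$ for all nodes $v,v'$.
\end{definition}

Error $4$ is possible with $\widetilde O(n^{4/3})$ edges \cite{DHZ00}, and polynomially fewer edges force polynomial error \cite{AB17}. A central question is how large the error must be when $H$ has only $O(n)$ edges. Table~\ref{tbl:prior} gives its history. The best known construction is due to Hoppenworth.

\begin{theorem}[\cite{Hop24}]\label{thm:upper}
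For every $\eps>0$, every $n$-node graph has an emulator with $O_\eps(n)$ edges and additive error $O(n^{1/(3+\sqrt5)+\eps})$.
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{|lc|lc|}
\hline
\multicolumn{2}{|c|}{Upper Bound} & \multicolumn{2}{c|}{Lower Bound}\\
\hline
$O(n^{1/3+\eps})$ & \cite{BV15} & $\Omega(n^{1/22})$ & \cite{AB17}\\
$O(n^{3/11+\eps})$ & \cite{BV21} & $\Omega(n^{1/18})$ & \cite{HP18}\\
$\widetilde O(n^{1/4})$ & \cite{Pet09} & $\Omega(n^{2/29})$ & \cite{LVWX22}\\
$\widetilde O(n^{0.222})$ & \cite{KP23} & $\Omega(n^{1/14})$, where $1/14<0.072$ & \cite{BHVWX24}\\
$O(n^{0.191})$ & \cite{Hop24} & $\Omega(n^{0.152})$ & this paper\\
\hline
\end{tabular}
\caption{Known bounds on the additive error of $O(n)$-size emulators.}\label{tbl:prior}
\end{table}

We show that the truth is much closer to Theorem~\ref{thm:upper} than to the previous lower bounds.

\begin{theorem}[Main Result]\label{thm:main}
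Let $\gamma=(7\sqrt3-1)/73=0.1523\ldots$. For every $\eps>0$ there is a $\delta>0$ with the following property. For all sufficiently large $n$, some $n$-node undirected unweighted graph has no emulator with at most $n^{1+\delta}$ edges and additive error at most $n^{\gamma-\eps}$.
\end{theorem}

\subsection{Our Contribution and the Remaining Gap}

The closest prior work is that of Bodwin, Hoppenworth, Vassilevska Williams, Wein, and Xu \cite{BHVWX24}. They argue that lower bound graphs should be designed to match the worst case of the upper bound analysis, and they achieve this for the inner graphs of their spanner lower bound. Their inner graphs for emulators are bicliques.

The proof of Theorem~\ref{thm:upper} is recursive. It covers the graph by clusters of radius about $r$, its worst case is a cluster with about $r^2$ nodes, and it handles such a cluster by building an emulator inside it. This suggests that a hard graph should have pieces with $r^2$ nodes, attached to the rest of the graph by $r$ paths of length $r$, for many values of $r$ at once. Our construction realizes this structure over a polynomial range of scales.

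We do not determine the optimal exponent, which now lies between $0.152$ and $0.191$. We also do not improve the $\Omega(n^{3/17})$ lower bound of \cite{BHVWX24} for spanners.

\subsection{Additional Results}

An \emph{exact hopset} of $G$ is a set $H$ of additional edges, each weighted by the distance in $G$ between its endpoints. Its \emph{hopbound} is the least $h$ such that every connected pair has a shortest path in $G\cup H$ with at most $h$ edges. For weighted graphs, the optimal hopbound at size $O(n)$ is $\widetilde\Theta(n^{1/2})$ \cite{BH23}. For unweighted graphs, the lower bounds have progressed from $n^{1/5-o(1)}$ \cite{KP22} to $\widetilde\Omega(n^{1/4})$ \cite{BH23} to $\Omega(n^{2/7})$ \cite{HXX25}. The last of these holds even at size $O(|E(G)|)$. We improve it at size $O(n)$.

\begin{theorem}\label{thm:hopset}
For every constant $C$, there is an infinite family of $n$-node undirected unweighted graphs on which every exact hopset with at most $Cn$ edges has hopbound $\Omega_C(n^{1/3})$.
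\end{theorem}

\section{Technical Overview}

This section is informal, and the proofs do not depend on it.

\subsection{The obstacle product and overlapping paths}

The obstacle product of Abboud and Bodwin \cite{AB17} starts from an outer graph with many unique shortest \emph{critical paths}, built from convex sets as in \cite{Hes03,CE06}. Say these paths have $L$ nodes. Each node becomes a biclique, and each edge becomes a path of length $\Theta(L)$. A route with error much less than $L$ must follow the outer critical path and use most of its biclique edges. In the previous emulator lower bounds, every biclique edge belongs to one critical path. This requirement makes the outer graph very large.

Much less is needed. An emulator edge that spans $j$ bicliques does only a $j/L$ fraction of the work for one critical path, so we can afford to let $L/j$ critical paths use it. Bodwin and Hoppenworth \cite{BH23} introduced this relaxation for hopsets. In their weighted graph, a node stores an integer, which we call a \emph{counter}. A critical path of slope $\alpha$ increases the counter by $\lfloor\alpha+\theta\rfloor$ at each layer, where the \emph{threshold} $\theta$ depends on the layer. Quadratic weights make these paths unique shortest paths. Deterministic variants of this idea appear in \cite{VXX24,HXX25}.

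The obstacle to using this graph for emulators is the size of its weights. The weights are about $L$ times larger than the smallest penalty for a detour, and that penalty must be about $L$. Subdividing every edge $L^2$ times is too expensive.

\subsection{Our construction: counters at many scales}

We use a counter $y_\ell\in\mathbb Z^3$ for each level $\ell$, updated about once every $t^\ell$ bicliques. An update of $y_{\ell+1}$ also subtracts a \emph{carry} from $y_\ell$. On a critical path the carries cancel the growth of $y_\ell$, so each counter stays in a small range. Nested obstacle products were used by Abboud, Bodwin, and Pettie \cite{ABP18} for sublinear additive error. Here the carries couple the levels, and the following two devices make the nesting cheap.

\paragraph{Pinned counters.}
A low-level counter $y_\ell$ exists only for a stretch of $t^{J(\ell)}$ bicliques, after which it is checked, deleted, and created again. A wrong update affects only one such stretch, so a penalty of about $t^{J(\ell)}$ suffices. Moreover, the low-level counters are absent when a high-level counter is updated. The layers that need long subdivided edges therefore have few edges. To spread the critical paths over the range of $y_\ell$, we initialize it with a digit of the update at level $J(\ell)$.

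\paragraph{A checksum.}
At the highest levels, edges are longer than the desired error, but the penalties for detours are still too small. We let each node store the total cost of the high-level updates modulo a number $F$. A route that moves forward and reaches the correct endpoint must overpay by a multiple of $F$ units. This multiplies both the smallest penalty and the number of nodes by $F$. The same device gives Theorem~\ref{thm:hopset}, which we prove first.

\section{Preliminaries}

We use the following notation.
\begin{itemize}
\item $|\pi|$ is the length of a path $\pi$, $x^+=\max(x,0)$, and $\bar a=a\bmod 2$.
\item Floors, remainders, and other scalar operations act on vectors coordinatewise.
\item Counters, steps, digits, and tags are integers or integer vectors.
\end{itemize}

\paragraph{Losses.}
In a layered graph, a \emph{gap} is the set of edges between two consecutive layers. Given a potential $\Phi$ on the nodes, the \emph{reduced length} of an edge traversed from $v$ to $v'$ is its length plus $\Phi(v)-\Phi(v')$. Suppose that all reduced lengths are positive, and that $\pi$ crosses each gap once, by a forward edge of least reduced length in that gap. Let $\pi'$ have the same endpoints as $\pi$. The \emph{loss} of $\pi'$ in a gap is the total reduced length of its crossings of that gap, minus that of $\pi$. Since $\pi'$ crosses every gap forward at least once,
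\begin{equation}\label{eq:loss}
\text{all losses are nonnegative, and they sum to } |\pi'|-|\pi|.
\end{equation}

\paragraph{Thresholds.}
For a power of two $D$ and an integer $r\ge0$, let $\theta_D(r)\in\{0,\frac1D,\dots,1-\frac1D\}$ be the binary fraction obtained by reversing the last $\log_2D$ bits of $r$. This is a periodic van der Corput sequence.

\begin{lemma}\label{lem:disc}
Let $\alpha$ be a multiple of $1/D$, and let $a_r=\lfloor\alpha+\theta_D(r)\rfloor$.
\begin{enumerate}
\item Any $D$ consecutive terms $a_r$ sum to $\alpha D$.
\item If $I=[m2^i,(m+1)2^i)$ with $2^i\le D$, then $|\sum_{r\in I}a_r-\alpha2^i|<1$.
\item For every $R\ge0$, we have $|\sum_{r<R}a_r-\alpha R|\le\log_2D$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $I$, the thresholds are $\theta_0+j/2^i$ for $0\le j<2^i$, where $0\le\theta_0<2^{-i}$. By Hermite's identity the sum is $\lfloor2^i(\alpha+\theta_0)\rfloor$. This proves Part 2, and the case $2^i=D$, $\theta_0=0$ proves Part 1. For Part 3, split $[0,R)$ into full periods and at most $\log_2D$ intervals as in Part 2.
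\end{proof}

\paragraph{Costs.}
For $\theta\in\{0,\frac1D,\dots,1-\frac1D\}$, define
\[
\cost_{D,\theta}(a)=Da(a+1)-(2D\theta+1)a.
\]
For integers $a\ge0$, this is an integer between $0$ and $Da(a+1)$.

\begin{lemma}\label{lem:cost}
Let $q(a)=\cost_{D,\theta}(a)-2D\xi a$, where $\xi$ is real. Suppose that $a^*\le\xi+\theta\le a^*+1-1/D$ for an integer $a^*$.
\begin{enumerate}
\item Every integer $a$ satisfies $q(a)-q(a^*)\ge|a-a^*|$.
\item If also $\xi-2h\in[\frac14,\frac34]$ for an integer $h$, then $q(a)-q(a^*)\ge\frac D2\,|\lfloor a/2\rfloor-h|$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{eq:incr}
q(a+1)-q(a)=2D(a+1-\theta-\xi)-1.
\end{equation}
This is at least $1$ for $a\ge a^*$ and at most $-1$ for $a<a^*$. In Part 2 we have $a^*\in\{2h,2h+1\}$, and \eqref{eq:incr} is at least $D/2$ for $a\ge2h+1$ and at most $-D/2$ for $a\le2h-1$.
\end{proof}

\section{Hopset Lower Bound}

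\begin{proof}[Proof of Theorem~\ref{thm:hopset}]
Let $b=\lceil288C\rceil$, let $K$ be a power of two, and let $F=4Kb^3$. The nodes are the integer triples $(r,y,z)\in[0,K]\times[0,2bK)\times[0,F)$, layered by $r$. For each step $a\in[0,b]$, write $c=\cost_{K,\theta_K(r)}(a)\le2Kb^2$. Join $(r,y,z)$ to $(r+1,y+a,(z+c)\bmod F)$ whenever the latter node exists. This edge has length $1$ if $z+c<F$ and length $2$ otherwise. We subdivide the edges of length $2$. There are at most $2Kb^3\le F$ of them for each pair $(r,y)$, so $n\le8bK^2F=O_C(K^3)$.

A critical path starts at any node $(0,y,z)$ with $y<bK$. It has a slope $\alpha\in[0,b)$ that is a multiple of $1/K$, and it takes the steps $\lfloor\alpha+\theta_K(r)\rfloor$. There are $p=b^2K^2F\ge36Cn$ critical paths.

Fix one of them, and use the potential $\Phi(r,y,z)=(2K\alpha y-z)/F$. An edge that changes $z$ to $z'$ has length $1+(c+z-z')/F$. Its forward reduced length is therefore $1+(c-2K\alpha a)/F\in[\frac12,\frac32]$. Its backward reduced length is at least $\frac12$, because the two reduced lengths sum to twice the length. By Lemma~\ref{lem:cost} and \eqref{eq:loss}, the critical path is a unique shortest path.

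Hence a hopset edge helps a critical path only if it joins two nodes of that path. Say these nodes are at distance $d\le2K$. The subpath between them determines at least $d/2$ consecutive steps. These include an interval as in Lemma~\ref{lem:disc}(2) of size at least $d/8$, which leaves at most $16K/d+1\le18K/d$ possible slopes. A slope and a node determine the critical path. So each hopset edge saves at most $18K$ hops in total over all critical paths. After adding $Cn\le p/36$ edges, the average critical pair still needs $K/2$ hops.
\end{proof}

\section{Emulator Lower Bound Construction}\label{sec:construction}

Fix a sufficiently large integer $u$, and let $t$ be a power of two that is sufficiently large in terms of $u$. Set
\[
s=\lceil\sqrt u\,\rceil,\qquad k=\lceil(2+\sqrt3)u\rceil,\qquad L=t^k,\qquad \rho=t^{-\kappa s},
\]
where $\kappa$ is a sufficiently large absolute integer constant. From now on, $O(\cdot)$ hides absolute constants and $\Theta_u(\cdot)$ hides constants that depend on $u$. The latter constants, and factors $(\log t)^{O(u)}$, can be absorbed into $t^{O(\log u)}$. Our goal is the following graph.

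\begin{theorem}[Properties of the Multiscale Product]\label{thm:graph}
There are an undirected unweighted graph $G$, an indexed family $\Pi$ of critical paths, and a number $X$ with the properties below. Some edges of $G$ are called \emph{jump edges}, and each jump edge has a \emph{time} in $\{1,\dots,L\}$.
\begin{enumerate}
\item $|V(G)|\le LX\,t^{s+O(\log u)}$. Also $LX=\Theta_u(t^\nu)$, where $\nu=\frac{23+15\sqrt3}{2}u+O(s)$ does not depend on $t$.
\item Every $\pi\in\Pi$ is a unique shortest path and has exactly one jump edge of each time.
\item Let $\pi'$ be a simple path with the same endpoints as $\pi\in\Pi$ and with $|\pi'|\le|\pi|+\rho L/8$. Then $\pi'$ contains at least $7L/8$ jump edges of $\pi$, and at most $L+|\pi'|-|\pi|$ jump edges in all.
\item Any two jump edges, possibly equal, with times $\tau\le\tau'$ lie together on at most
\[
\frac{|\Pi|}{(\tau'-\tau+1)X}\;t^{-3s+O(\log u)}
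\]
critical paths.
\end{enumerate}
\end{theorem}

In this section we build $G$ and $\Pi$ and prove Property 1. The other properties are proved in Section~\ref{sec:analysis}.

\subsection{Parameters}

The \emph{levels} are the integers $\ell\in[1-s,k]$. A level is \emph{pinned} if $\ell<u$ and \emph{top} if $\ell\ge u$. The pinned levels $\ell\le0$ are also called \emph{base} levels. Let
\[
\zeta=\frac{3-\sqrt3}{6},\qquad \eta=\frac2{\sqrt3},\qquad A=1+\zeta+\eta=\frac{3+\sqrt3}{2}.
\]
At level $\ell$, each coordinate of a critical path will have a high digit with about $t^{\beta_\ell}$ possible values and a low digit with about $t^{\zeta_\ell}$ possible values. Its counter will have about $t^{\omega_\ell}$ possible values.

\begin{definition}[Exponents]\label{def:exp}
For base levels, set $\beta_\ell=2$ and $\zeta_\ell=f_\ell=0$. For $\ell\ge1$, in increasing order, set
\[
\zeta_\ell=\begin{cases}\zeta&\ell<u,\\0&\ell=u,\\ \omega_{\ell-1}/2&\ell>u,\end{cases}
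\qquad
(f_\ell,\beta_\ell)=\begin{cases}(\frac13-\zeta_i,\ \frac13-\zeta_i+\omega_i)&\ell=J(i)\text{ for a pinned level }i,\\ (\frac13,\frac13)&\text{other }\ell<J(u-1),\\ (0,0)&\ell>J(u-1).\end{cases}
\]
Here $\omega_\ell=\beta_\ell$ for $\ell<0$, $\omega_\ell=\beta_\ell+1$ for $\ell\ge0$, and
\[
d_\ell=\sum_{i\le\ell}(\beta_i+\zeta_i),\qquad J(\ell)=\ell^++\lceil d_\ell\rceil+2 .
\]
\end{definition}

The function $J$ is strictly increasing and satisfies $J(\ell)\ge\ell^++2$, so the recursion is well defined. In particular, $\ell<J(u-1)$ holds automatically for $\ell<u$. If $\ell=J(i)$ for a pinned level $i$, we say that $\ell$ \emph{owns} $i$. Define
\[
B(\ell)=\sum_{i\le\ell}\beta_i,\qquad
S(\ell)=3\min(\ell+s,s)+3\!\!\sum_{i<u,\ J(i)\le\ell}\!\!\omega_i,\qquad
\Rev(\ell)=3\sum_{i\le\ell}f_i+3\sum_{J(i)\le\ell}\zeta_i .
\]
The quantity $S(\ell)$ will measure the variables that are absent at level $\ell$. The quantity $\Rev(\ell)$ will measure the digits revealed by a stretch of $t^\ell$ jump edges. The next lemma is a calculation, which we give in Appendix~\ref{app:exp}.

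\begin{lemma}\label{lem:exp}
Write $\hat\ell=\min(\ell^+,Au)$.
\begin{enumerate}
\item The numbers $\beta_\ell$, $\zeta_\ell$, and $J(\ell+1)-J(\ell)$ are all $O(\log u)$.
\item For all levels, $B(\ell)=\eta\hat\ell+O(s)$ and $S(\ell)=(1+\sqrt3)\hat\ell+O(s)$. For $\ell\le u$, we have $d_\ell=(A-1)\ell^++O(s)$ and $J(\ell)=A\ell^++O(s)$. In particular, $J(u)\le k$.
\item For all levels, $2B(\ell)\le S(\ell)+s+O(\log u)$.
\item For $0\le\ell\le k$, we have $\Rev(\ell)\ge\ell-O(\log u)$.
\end{enumerate}
\end{lemma}

We now fix the integer parameters, all of which are powers of two. Let $\pw{x}$ be the least power of two that is at least $t^x$. Let $t_\ell=1$ for $\ell<0$ and $t_\ell=t$ for $\ell\ge0$. Set
\[
b_\ell=\begin{cases}t^2&\ell\le0,\\ \pw{f_\ell}\,w_i&\ell\text{ owns }i,\\ \pw{f_\ell}&\text{otherwise},\end{cases}
\qquad w_\ell=16b_\ell t_\ell,\qquad c_\ell=\pw{\zeta_\ell}.
\]
The denominators of our slopes will be
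\[
E_{1-s}=4,\qquad D_\ell=2c_\ell E_\ell,\qquad E_{\ell+1}=16b_\ell D_\ell .
\]
Let $\Gamma_\ell$ be the largest applicable number in the list
\begin{equation}\label{eq:gamma}
D_\ell\ \ (\ell=1-s),\qquad 2^{10}w_{\ell-1}b_{\ell-1}\Gamma_{\ell-1}\ \ (\ell>1-s),\qquad \rho\,t^{J(\ell)}D_\ell\ \ (\ell<u),\qquad \rho L\ \ (\ell=u).
\end{equation}
Finally, let $\lambda_\ell=\Gamma_\ell/D_\ell$. Edges at level $\ell$ will have length roughly $\Gamma_\ell$, and a wrong step at that level will lose at least $\lambda_\ell$.

\begin{claim}\label{clm:param}
The parameters satisfy the following.
\begin{enumerate}
\item $E_{\ell+1}$ divides $t^{J(\ell)-(\ell+1)^+}$.
\item Each $\lambda_\ell$ is a positive integer, and $\lambda_{\ell-1}$ divides $\lambda_\ell$.
\item $\Gamma_\ell\le t^{\ell^++S(\ell)+s+O(\log u)}$.
\end{enumerate}
\end{claim}
\begin{proof}
By induction, $b_\ell=\Theta_u(t^{\beta_\ell})$, $w_\ell=\Theta_u(t^{\omega_\ell})$, and $E_{\ell+1}=\Theta_u(t^{d_\ell})$. Part 1 follows because $J(\ell)-(\ell+1)^+\ge d_\ell+1$. For Part 2, note that $\lambda_{1-s}\ge1$ and $\lambda_\ell/\lambda_{\ell-1}\ge32w_{\ell-1}/c_\ell\ge1$.

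For Part 3, unroll the second entry of \eqref{eq:gamma}. This shows that $\Gamma_\ell$ is one of the other entries at some level $i\le\min(\ell,u)$, multiplied by
\[
\prod_{i\le j<\ell}2^{10}w_jb_j=\Theta_u\!\left(t^{\ell^+-i^++2B(\ell-1)-2B(i-1)}\right).
\]
If that entry is $D_{1-s}=8$, apply Lemma~\ref{lem:exp}(3). Otherwise the entry is $t^{(2A-1)i^+-\kappa s+O(s)}$ by Lemma~\ref{lem:exp}(2) and the choice of $k$. Since $2\eta\le2A-2=1+\sqrt3$ and $i^+\le\hat\ell$, we get
\[
\log_t\Gamma_\ell\le\ell^++(2A-2)i^++2\eta(\hat\ell-i^+)-\kappa s+O(s)\le\ell^++S(\ell)-\kappa s+O(s).
\]
The hidden constant does not depend on $\kappa$, and we choose $\kappa$ to exceed it.
\end{proof}

\subsection{Slopes}

A \emph{digit string} consists of a \emph{high digit} $h_\ell\in[b_\ell,2b_\ell)$ and a \emph{low digit} $g_\ell\in[0,c_\ell)$ for each level. Starting from $\varphi_{1-s}=\frac14$ and $\sigma_{1-s}=0$, it determines
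\begin{equation}\label{eq:slopes}
\mu_\ell=2h_\ell+\varphi_\ell,\qquad
\alpha_\ell=\mu_\ell+\frac{\lceil D_\ell\sigma_\ell\rceil+g_\ell}{D_\ell},\qquad
\varphi_{\ell+1}=\frac{\mu_\ell+\alpha_\ell}{16b_\ell},\qquad
\sigma_{\ell+1}=\frac{w_\ell\Gamma_\ell\alpha_\ell}{\Gamma_{\ell+1}} .
\end{equation}
Level $\ell$ will have two kinds of steps, with averages $\mu_\ell$ and $\alpha_\ell$. Steps of the first kind produce a carry with frequency $\varphi_\ell$. The correction $\sigma_\ell$ accounts for the value of a carry to the level below.

\begin{claim}\label{clm:slopes}
The following hold at every level $\ell$.
\begin{enumerate}
\item $\varphi_\ell\in[\frac14,\frac12)$ is a multiple of $1/E_\ell$, $\alpha_\ell$ is a multiple of $1/D_\ell$, and $0\le\sigma_\ell\le2^{-8}$.
\item $\mu_\ell\le\alpha_\ell-\sigma_\ell<\mu_\ell+\frac1{2E_\ell}$. Both $\alpha_\ell$ and $\alpha_\ell-\sigma_\ell$ lie in $2h_\ell+[\frac14,\frac34]$.
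\item If two digit strings have $\varphi_\ell\le\varphi'_\ell$, then $0\le\sigma'_\ell-\sigma_\ell\le\varphi'_\ell-\varphi_\ell$.
\end{enumerate}
\end{claim}
\begin{proof}
Parts 1 and 3 are clear at the lowest level. Part 1 implies Part 2 at the same level, since $(g_\ell+1)/D_\ell\le1/(2E_\ell)$. Then $\mu_\ell,\alpha_\ell\in[2b_\ell,4b_\ell)$. Together with $w_\ell\Gamma_\ell/\Gamma_{\ell+1}\le1/(2^{10}b_\ell)$, this gives Part 1 at level $\ell+1$.

Now assume Part 3 at level $\ell$. We first show that $\mu_\ell<\mu'_\ell$ implies $\alpha_\ell<\alpha'_\ell$. If $h_\ell<h'_\ell$, this follows from Part 2. Otherwise $h_\ell=h'_\ell$ and $\varphi'_\ell\ge\varphi_\ell+1/E_\ell$. Then $\sigma'_\ell\ge\sigma_\ell$, and so
\[
\alpha_\ell<\mu_\ell+\sigma_\ell+\tfrac1{2E_\ell}<\mu'_\ell+\sigma'_\ell\le\alpha'_\ell.
\]
It follows that if $\varphi_{\ell+1}\le\varphi'_{\ell+1}$, then both $\mu_\ell\le\mu'_\ell$ and $\alpha_\ell\le\alpha'_\ell$. Hence
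\[
0\le\sigma'_{\ell+1}-\sigma_{\ell+1}\le\frac{\alpha'_\ell-\alpha_\ell}{2^{10}b_\ell}\le\varphi'_{\ell+1}-\varphi_{\ell+1}.\qedhere
\]
\end{proof}

By Part 3 and linear interpolation, we can fix a nondecreasing $1$-Lipschitz function $\Psi:\mathbb R\to\mathbb R$ such that $\sigma_u=\Psi(\varphi_u)$ for every digit string.

\subsection{Construction of $G$}

We first build a layered graph with positive integer edge lengths.

\paragraph{Layers.}
A \emph{segment} of level $-s$ is a single \emph{jump gap}. For $\ell\ge1-s$, a segment of level $\ell$ consists of an \emph{opening gap} of level $\ell$, then $t_{\ell-1}$ segments of level $\ell-1$, and then a \emph{closing gap} of level $\ell$. Its first and last layers are its \emph{boundary}, and the other layers are its \emph{interior}.

The whole graph is one segment of level $k$. There are $t^{k-\ell^+}$ segments of level $\ell$, each with $t^{\ell^+}$ jump gaps. Number them $r=0,1,\dots$ from left to right. In segment $r$, the opening gap has threshold $\theta_{E_\ell}(r)$ and the closing gap has threshold $\theta_{D_\ell}(r)$. The jump gaps receive the times $1,\dots,L$ from left to right.

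\paragraph{Vertex Set.}
A layer has one node for each assignment to the variables that are present in it. Let $M=4\log_2D_k$ and $F=D_u$. The variables are as follows.
\begin{itemize}
\item Each level $\ell$ has a \emph{counter} $y_\ell\in[-Mw_\ell,Mw_\ell]^3$. A top counter is present in every layer. A pinned counter $y_\ell$ is present only in the interiors of the segments of level $J(\ell)$.
\item Each base level $\ell$ has a \emph{tag} $x_\ell\in[0,t)^3$, present only in the interiors of the segments of level $\ell$.
\item The \emph{checksum} $z\in\mathbb Z/F\mathbb Z$ is present in every layer.
\end{itemize}
Since $J(\ell)\ge\ell+2$, the counter $y_\ell$ is present on both sides of every gap of level $\ell$ or $\ell+1$.

\paragraph{Edge Set.}
In a jump gap, two nodes are joined by a \emph{jump edge} of length $1$ whenever they agree on all variables other than tags. Thus a jump gap is a disjoint union of bicliques.

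An edge $e$ in a gap of level $\ell$ with threshold $\theta$ has a \emph{step} $a\in[2b_\ell,4b_\ell)^3$. Write $h=\lfloor a/2\rfloor$. There is an edge with step $a$ between every pair of nodes that satisfy the following rules, read from left to right. Variables that are not mentioned do not change.
\begin{itemize}
\item The counter $y_\ell$ increases by $a$.
\item In an opening gap with $\ell>1-s$, the counter $y_{\ell-1}$ decreases by the carry $w_{\ell-1}\bar a$.
\item If $\ell$ owns $i$, then $y_i=h\bmod w_i$ at the endpoint of $e$ where $y_i$ is present.
\item If $\ell$ is a base level, then at the endpoint where $x_\ell$ is present, $x_\ell=h\bmod t$ in an opening gap and $x_\ell=\lfloor h/t\rfloor\bmod t$ in a closing gap.
\item If $\ell$ is a top level, then $z$ increases by the integer $\chi(e)$ defined below.
\end{itemize}
The length of $e$ is $128\,\Gamma_\ell b_\ell^2+\cost(e)$, where
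\[
\cost(e)=\lambda_\ell\sum_{j=1}^3\cost_{D_\ell,\theta}(a_j).
\]
For top levels, we set
\[
\chi(e)=\frac{\cost(e)}{\lambda_u}+\begin{cases}\lfloor2D_u\Psi(1-\theta)\rfloor\,(\bar a_1+\bar a_2+\bar a_3)&\text{in an opening gap of level }u,\\0&\text{otherwise.}\end{cases}
\]
The lengths and the values $\chi(e)$ are integers by Claim~\ref{clm:param}(2).

\paragraph{Edge Subdivision.}
We obtain $G$ by replacing every edge with an unweighted path of the same length. Jump edges are unaffected. Simple paths between original nodes correspond exactly in the two graphs, so we continue to describe them in terms of gaps and steps.

\paragraph{Critical Paths $\Pi$.}
A critical path is indexed by three digit strings, an initial value in $[0,w_\ell)^3$ for each top counter $y_\ell$, and an initial checksum. There is one digit string per coordinate, so the quantities in \eqref{eq:slopes} now become vectors. The path moves forward from the first layer to the last. In segment $r$ of level $\ell$, it takes
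\[
\text{the opening step }\lfloor\mu_\ell+\theta_{E_\ell}(r)\rfloor\qquad\text{and the closing step }\lfloor\alpha_\ell+\theta_{D_\ell}(r)\rfloor.
\]
Both steps satisfy $\lfloor a/2\rfloor=h_\ell$ by Claim~\ref{clm:slopes}. In a jump gap, the path changes each tag $x_\ell$ from $h_\ell\bmod t$ to $\lfloor h_\ell/t\rfloor\bmod t$. We count critical paths by their indices, even if two indices give the same path.

\begin{claim}
Every index defines a path in $G$.
\end{claim}
\begin{proof}
We must check that the counters stay in range, and that a pinned counter has the required value when it is deleted. Work in one coordinate. Let $\Delta_\ell$ be the sum of all steps added to $y_\ell$ before a given layer, minus all carries subtracted from it. Clearly $|\Delta_k|\le w_k$.

Let $\ell<k$, and suppose that $R$ opening gaps of level $\ell+1$ precede the layer. The parities of their steps are $\lfloor\varphi_{\ell+1}+\theta_{E_{\ell+1}}(r)\rfloor$ for $r<R$. The numbers of preceding opening and closing gaps of level $\ell$ both lie between $(R-1)t_\ell$ and $Rt_\ell$. By \eqref{eq:slopes},
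\[
t_\ell(\mu_\ell+\alpha_\ell)=w_\ell\varphi_{\ell+1}\le w_\ell/2.
\]
The main terms in Lemma~\ref{lem:disc}(3) therefore cancel, and $|\Delta_\ell|\le w_\ell/2+(w_\ell+2)\log_2D_k\le(M-1)w_\ell$.

If $\ell$ is pinned, then at the boundary of a segment of level $J(\ell)$ both numbers equal $Rt_\ell$, and $E_{\ell+1}$ divides $R$ by Claim~\ref{clm:param}(1). Since $E_\ell$ and $D_\ell$ divide $E_{\ell+1}$, Lemma~\ref{lem:disc}(1) gives $\Delta_\ell=0$ there. So $y_\ell$ is deleted with the same value $h_{J(\ell)}\bmod w_\ell$ with which it was created. Every counter thus equals an initial value in $[0,w_\ell)$ plus $\Delta_\ell$, and stays in range.
\end{proof}

\subsection{Size of $G$}

Define $X=F\,t^{3s}\prod_\ell w_\ell^3$. Each pinned level is owned by exactly one level, so $\prod_\ell b_\ell=t^{2s}\prod_{\ell\ge1}\pw{f_\ell}\prod_{i<u}w_i$. Hence
\begin{equation}\label{eq:count}
|\Pi|=F\prod_{\ell\ge u}w_\ell^3\prod_\ell(b_\ell c_\ell)^3=X\,t^{3s}\prod_{\ell\ge1}\big(\pw{f_\ell}\,c_\ell\big)^3 .
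\end{equation}

\begin{proof}[Proof of Property 1 of Theorem~\ref{thm:graph}]
There are $O(sL)$ layers, each with at most $Xt^{O(\log u)}$ nodes. Now consider a boundary layer of a segment of level $\ell$. It lacks the tags $x_i$ with $i\le\ell$ and the pinned counters $y_i$ with $J(i)\le\ell$, so it has at most $Xt^{-S(\ell)+O(\log u)}$ nodes. An edge of level $\ell$ is determined by its gap, its step, and its endpoint in such a layer. Its length is $O(\Gamma_\ell b_\ell^2)$. By Lemma~\ref{lem:exp}(1) and Claim~\ref{clm:param}(3), the number of nodes added by subdividing these edges is at most
\[
2t^{k-\ell^+}\cdot Xt^{-S(\ell)+O(\log u)}\cdot(2b_\ell)^3\cdot O(\Gamma_\ell b_\ell^2)\le LX\,t^{s+O(\log u)}.
\]
Summing over levels gives the bound on $|V(G)|$. Finally, $LX=\Theta_u(t^\nu)$, where by Lemma~\ref{lem:exp}(2)
\[
\nu=k+d_{u-1}+3s+3\sum_\ell\omega_\ell=4k+(A-1)u+3\eta Au+O(s)=\frac{23+15\sqrt3}{2}\,u+O(s).\qedhere
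\]
\end{proof}

\section{Emulator Lower Bound Analysis}\label{sec:analysis}

\subsection{Nearly Shortest Paths}

Fix $\pi\in\Pi$ and a simple path $\pi'$ with the same endpoints. All digits and slopes below are those of $\pi$. We use the potential
\[
\Phi(v)=\sum_{\ell:\ y_\ell\text{ present at }v}\langle p_\ell,y_\ell\rangle,\qquad\text{where } p_\ell=2\Gamma_\ell\alpha_\ell .
\]
By \eqref{eq:slopes} and Claim~\ref{clm:slopes}, in each coordinate we have
\begin{equation}\label{eq:mult}
0\le p_\ell\le8\Gamma_\ell b_\ell\qquad\text{and}\qquad w_{\ell-1}p_{\ell-1}=2\Gamma_\ell\sigma_\ell\le\Gamma_\ell/128 .
\end{equation}
Call a gap \emph{good} if $\pi'$ crosses it exactly once and, unless it is a jump gap, takes the same step as $\pi$. Otherwise call it \emph{bad}.

\begin{claim}\label{clm:loss}
The potential $\Phi$ satisfies the hypotheses of \eqref{eq:loss}. A bad gap of level $\ell$ has loss at least $\lambda_\ell$. Its loss is at least $\Gamma_\ell/4$ if $\pi'$ crosses it more than once, or with a step $a$ such that $\lfloor a/2\rfloor\ne h_\ell$. The loss in a jump gap is the number of crossings minus one.
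\end{claim}
\begin{proof}
Jump edges do not change $\Phi$, so their reduced length is $1$ in both directions. By \eqref{eq:mult}, an edge of level $\ell$ changes $\Phi$ by at most $3(32\Gamma_\ell b_\ell^2+2\Gamma_\ell/128)\le97\Gamma_\ell b_\ell^2$ in absolute value. Its reduced length is therefore at least $\Gamma_\ell$ in both directions.

The forward reduced length of such an edge is $128\Gamma_\ell b_\ell^2$ plus one term for each coordinate. Fix a coordinate, with step $a$ and $h=\lfloor a/2\rfloor$. Using $\bar a=a-2h$ and \eqref{eq:mult}, its term is
\begin{equation}\label{eq:reduced}
\lambda_\ell\big(\cost_{D_\ell,\theta}(a)-2D_\ell\xi a\big)+U(h),
\end{equation}
where
\[
\begin{array}{lll}
\xi=\alpha_\ell-\sigma_\ell,&U(h)=-4\Gamma_\ell\sigma_\ell h-p_i\,(h\bmod w_i)&\text{in an opening gap,}\\[2pt]
\xi=\alpha_\ell,&U(h)=p_i\,(h\bmod w_i)&\text{in a closing gap.}
\end{array}
\]
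The terms with $p_i$ appear only if $\ell$ owns $i$. By \eqref{eq:mult}, $|U(h)-U(h_\ell)|\le\frac3{128}\Gamma_\ell|h-h_\ell|$.

Both parts of Lemma~\ref{lem:cost} apply with $D=D_\ell$ and with $a^*$ the step of $\pi$. In a closing gap, this is because $\xi+\theta$ is a multiple of $1/D_\ell$. In an opening gap, $\mu_\ell+\theta$ is a multiple of $1/E_\ell$, and $0\le\xi-\mu_\ell<1/(2E_\ell)\le1/E_\ell-1/D_\ell$ by Claim~\ref{clm:slopes}(2).

So replacing $a^*$ by $a\neq a^*$ increases \eqref{eq:reduced} by at least $\lambda_\ell$ if $h=h_\ell$. If $h\ne h_\ell$, the increase is at least $(\frac12-\frac3{128})\Gamma_\ell\ge\Gamma_\ell/4\ge\lambda_\ell$. The claim follows.
\end{proof}

We next use the checksum to rule out every deviation at the top levels.

\begin{claim}\label{clm:checksum}
If $|\pi'|\le|\pi|+\rho L/8$, then all gaps of top levels are good.
\end{claim}
\begin{proof}
Top levels have $\Gamma_\ell\ge\Gamma_u\ge\rho L$. By Claim~\ref{clm:loss}, $\pi'$ crosses each top gap once, and with the same high digits as $\pi$. Let $e$ and $e'$ denote the edges of $\pi$ and $\pi'$ in a top gap, with steps $a$ and $a'$. Let $T$ be the total loss in the top gaps, and suppose for a contradiction that $T>0$.

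Compare the total change of $\Phi$ across the top gaps on the two paths. Top counters change only in top gaps, and the paths have the same endpoints, so these counters contribute equally. Creations and deletions of pinned counters also contribute equally, because the high digits agree. Only the carries subtracted from $y_{u-1}$ remain. Write $\sum^*$ for a sum over the opening gaps of level $u$ and the three coordinates. Then
\[
T=\sum_{\text{top gaps}}\big(\cost(e')-\cost(e)\big)+{\sum}^*\,2\Gamma_u\sigma_u(\bar a'-\bar a).
\]
By the definition of $\chi$, this gives
\begin{equation}\label{eq:check}
\lambda_u\sum_{\text{top gaps}}\big(\chi(e')-\chi(e)\big)=T+\lambda_u{\sum}^*\big(\lfloor2D_u\Psi(1-\theta)\rfloor-2D_u\Psi(\varphi_u)\big)(\bar a'-\bar a).
\end{equation}

Consider a term $Z$ of the last sum with $\bar a'\ne\bar a$. Let $\lambda_uQ$ be the contribution of the same gap and coordinate to $T$, so that $Q\ge1$. Since $c_u=1$, we have $D_u=2E_u$. Thus $N=D_u|1-\theta-\varphi_u|$ is an even integer, and the number $\xi$ in \eqref{eq:reduced} satisfies $\varphi_u\le\xi-2h_u<\varphi_u+1/D_u$. We compute $Q$ from \eqref{eq:incr}, and we bound $Z$ using that $\Psi$ is nondecreasing and $1$-Lipschitz.
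\begin{itemize}
\item If $\bar a=0$, then $\varphi_u<1-\theta$ and $N\ge2$. We get $Q\ge2N-3\ge N/2$ and $-1<Z\le2N$.
\item If $\bar a=1$, then $\varphi_u\ge1-\theta$. We get $Q\ge2N+1$ and $0\le Z\le2N+1$.
\end{itemize}
In both cases $-Q<Z\le4Q$. The right side of \eqref{eq:check} is therefore positive and at most $5T\le\frac58\rho L<\Gamma_u=\lambda_uF$. But the two paths have the same initial and final checksums, so the left side is a multiple of $\lambda_uF$. This is a contradiction, and so $T=0$.
\end{proof}

\begin{proof}[Proof of Properties 2 and 3 of Theorem~\ref{thm:graph}]
Assume $|\pi'|\le|\pi|+\rho L/8$. Say that a bad jump gap \emph{spoils} itself. Say that a bad gap of a pinned level $\ell$ spoils all $t^{J(\ell)}$ jump gaps in the segment of level $J(\ell)$ that contains it. By Claim~\ref{clm:checksum}, there are no other bad gaps. Since $\lambda_\ell\ge\rho t^{J(\ell)}$ for pinned levels, Claim~\ref{clm:loss} and \eqref{eq:loss} show that at most $(|\pi'|-|\pi|)/\rho\le L/8$ jump gaps are spoiled.

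Consider an unspoiled jump gap. The path $\pi'$ crosses it once, and we show that it uses the same edge as $\pi$.
\begin{itemize}
\item The top counters and the checksum agree, because all top gaps are good.
\item Let $\ell$ be pinned, and let $Y$ be the segment of level $J(\ell)$ around the jump gap. The value of $y_\ell$ is determined by the crossings of the opening gap of $Y$ and of the gaps of levels $\ell$ and $\ell+1$ in $Y$. If one of these were bad, it would have a pinned level $i\ge\ell$. It would then spoil all of $Y$, since $J(i)\ge J(\ell)$. So they are all good, and $y_\ell$ agrees.
\item The opening and closing gaps of the base segments around the jump gap are good, since otherwise they would spoil it. These segments contain no other jump gap, so the steps in those gaps determine the tags on both sides of the jump.
\end{itemize}
Thus $\pi'$ contains at least $7L/8$ jump edges of $\pi$. The bound on its total number of jump edges follows from \eqref{eq:loss} and the last sentence of Claim~\ref{clm:loss}. This proves Property 3.

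If $|\pi'|\le|\pi|$, then all losses vanish. Every gap is then good and no jump gap is spoiled, so $\pi'=\pi$. This proves Property 2.
\end{proof}

\subsection{Overlap of Critical Paths}

For $\ell\ge1$, the \emph{free part} of $h_\ell$ is $\lfloor h_\ell/w_i\rfloor$ if $\ell$ owns $i$, and is $h_\ell$ otherwise. It has $\pw{f_\ell}^3$ possible values. The \emph{free digits} of a critical path are these free parts together with all its low digits. By \eqref{eq:count}, there are $|\Pi|/(Xt^{3s})$ choices of free digits.

\begin{claim}\label{clm:decode}
The index of a critical path is determined by its free digits and any one of its jump edges.
\end{claim}
\begin{proof}
The tags at the two ends of the jump edge give $h_\ell$ for all base levels. We recover the other high digits in increasing order of level. If $\ell\ge1$ owns no level, then $h_\ell$ is a free digit.

Suppose that $\ell$ owns $i$. The digits at levels up to $i$ are already known, and they determine $\mu_i$, $\alpha_i$, and $\varphi_{i+1}$. These determine all steps at level $i$ and the parities of all opening steps at level $i+1$. So we know every change made to $y_i$. From its value at the jump edge, we recover its initial value $h_\ell\bmod w_i$. Together with the free part, this gives $h_\ell$.

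Once all digits are known, so are all steps. The jump edge then determines the initial top counters and the initial checksum.
\end{proof}

\begin{proof}[Proof of Property 4 of Theorem~\ref{thm:graph}]
Let $j=\tau'-\tau+1$. If $j<t^2$, the bound follows from Claim~\ref{clm:decode}. Otherwise let $m=\lfloor\log_tj\rfloor-1$, so that a whole segment of level $m$ lies between the two jump edges. By Property 2, all critical paths through both edges coincide on this segment.

These paths therefore have the same $h_\ell$ for every $\ell\le m$. If $J(\ell)\le m$, then the segment contains $D_\ell$ consecutive closing gaps of level $\ell$, by Claim~\ref{clm:param}(1). The steps in these gaps determine $\alpha_\ell$, by Lemma~\ref{lem:disc}(1). Since $J$ is increasing, \eqref{eq:slopes} and induction show that the paths have the same $g_\ell$ whenever $J(\ell)\le m$.

We have fixed free digits that have at least $t^{\Rev(m)}$ possible values in total. By Lemma~\ref{lem:exp}(4), this is at least $j\,t^{-O(\log u)}$. The bound now follows from Claim~\ref{clm:decode}.
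\end{proof}

\subsection{Completing the Proof}

\begin{lemma}\label{lem:size}
Every emulator $H$ of $G$ with additive error at most $\rho L/8$ has at least $LX\,t^{3s-O(\log u)}$ edges.
\end{lemma}
\begin{proof}
For each edge $e$ of $H$, fix a shortest path $R_e$ in $G$ between its endpoints. The weight of $e$ is at least $|R_e|$. Let $j_e$ be the number of jump edges of $R_e$. Say that $e$ \emph{serves} $\pi\in\Pi$ if $j_e\ge1$ and $\pi$ contains at least $j_e/4$ of them.

Fix $\pi\in\Pi$. Take a shortest path in $H$ between its endpoints, and replace each edge $e$ by $R_e$. This gives a walk $W$ in $G$ with $|W|\le|\pi|+\rho L/8$. Erase its loops to obtain a simple path $\pi'$. By Property 3, $W$ contains at least $7L/8$ jump edges of $\pi$. Also, the number of times that $W$ traverses a jump edge is at most
\[
(L+|\pi'|-|\pi|)+(|W|-|\pi'|)\le2L .
\]
The edges that do not serve $\pi$ thus supply at most $L/2$ jump edges of $\pi$ to $W$. Hence
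\begin{equation}\label{eq:serve}
\sum_{e\text{ serves }\pi}j_e\ge\frac{3L}8 .
\end{equation}

Now fix $e$, and suppose that it serves $\pi$. The $m\ge j_e/4$ jump edges shared by $\pi$ and $R_e$ have distinct times. Sort them by time, and pair each of the first $\lceil m/3\rceil$ with each of the last $\lceil m/3\rceil$. This gives at least $(j_e/12)^2$ ordered pairs whose times satisfy $\tau'-\tau+1\ge j_e/12$. There are only $j_e^2$ ordered pairs of jump edges of $R_e$. By Property 4, the number of critical paths that $e$ serves is therefore at most
\[
144\cdot\frac{12\,|\Pi|}{j_eX}\;t^{-3s+O(\log u)}.
\]
Summing \eqref{eq:serve} over $\Pi$ gives $\frac38L|\Pi|\le|E(H)|\cdot\frac{|\Pi|}{X}\,t^{-3s+O(\log u)}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $u\to\infty$, we have $\log u=o(s)$ and $s=o(u)$. In particular,
\[
\frac{k-\kappa s}{\nu+2s}\longrightarrow\frac{2(2+\sqrt3)}{23+15\sqrt3}=\frac{7\sqrt3-1}{73}=\gamma .
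\]
Fix $u$ so large that this ratio exceeds $\gamma-\eps$, and so that the terms $O(\log u)$ in Property 1 and Lemma~\ref{lem:size} are at most $s/2$.

Given a large $n$, let $t$ be the largest power of two with $LXt^{2s}\le n$. Then $|V(G)|\le n$ and $n=\Theta_u(t^{\nu+2s})$. Add isolated nodes to $G$ until it has exactly $n$ nodes; no emulator edge can touch them. For large $n$ we have $\rho L/8=t^{k-\kappa s}/8\ge n^{\gamma-\eps}$. By Lemma~\ref{lem:size}, an emulator with error at most $n^{\gamma-\eps}$ has at least $LXt^{5s/2}=\Theta_u(n\,t^{s/2})$ edges. This exceeds $n^{1+\delta}$ for $\delta=s/(3(\nu+2s))$ and large $n$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:exp}}\label{app:exp}

\paragraph{Part 1.}
If $\ell$ owns $i$, then $\beta_\ell\le\beta_i+\frac43$. All other levels have $\beta_\ell\le2$. Every pinned level has $\beta_i\ge\frac13$, so $J(i)\ge\frac43i$ for $1\le i<u$. A sequence $i,J(i),J(J(i)),\dots$ therefore contains $O(\log u)$ pinned levels. This gives $\beta_\ell=O(\log u)$, and the other two bounds follow from Definition~\ref{def:exp}.

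\paragraph{Part 2.}
For $0\le i<u$, Definition~\ref{def:exp} gives
\begin{align*}
J(i)&=(1+\zeta)i+B(i)+O(1),\\
B(J(i))&=2s+\tfrac13J(i)-\zeta i+\sum_{j\le i}\omega_j=\tfrac13J(i)+(1-\zeta)i+B(i)+O(s).
\end{align*}
Let $e(\ell)=B(\ell)-\eta\ell$. Our constants satisfy $(\eta-\frac13)A=1-\zeta+\eta$, as both sides equal $(3+5\sqrt3)/6$. Substituting, we obtain
\[
e(J(i))=\left(\tfrac43-\eta\right)e(i)+O(s).
\]
For $0\le\ell\le J(0)=2s+2$, we have $e(\ell)=O(s)$. Every other $\ell\le J(u-1)$ satisfies $J(i)\le\ell<J(i+1)$ for some $0\le i<u$. Then $e(\ell)=e(J(i))+O(\log u)$, by Part 1 and because the levels in $(J(i),\ell]$ have $\beta=\frac13$. So the maximum $e^*$ of $|e|$ on $[0,J(u-1)]$ satisfies $e^*\le(\frac43-\eta)e^*+O(s)$. Since $0<\frac43-\eta<1$, we get $e^*=O(s)$.

The estimates for $d_\ell$ and $J(\ell)$ follow. So does the estimate for $B$, because $B$ is constant beyond $J(u-1)=Au+O(s)$.

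For $S(\ell)$, let $i$ be the largest pinned level with $J(i)\le\ell$. If there is none, then $S(\ell)$ and $\hat\ell$ are both $O(s)$. Otherwise $i^+=\hat\ell/A+O(s)$, and
\[
S(\ell)=3\big(B(i)+i^+\big)+O(s)=\frac{3(1+\eta)}{A}\,\hat\ell+O(s)=(1+\sqrt3)\hat\ell+O(s).
\]

\paragraph{Part 3.}
For $\ell\le0$, we have $2B(\ell)=4(\ell+s)\le3(\ell+s)+s=S(\ell)+s$. Next suppose that $0\le\ell<J(u-1)$, and let $i<u$ be the least level with $J(i)>\ell$. Since $\zeta\le\frac12$,
\[
\ell<J(i)\le(1+\zeta)i^++B(i)+3\le\frac32\sum_{j\le i}\omega_j+3 .
\]
Hence $S(\ell)=3s+3\sum_{j<i}\omega_j\ge3s+2\ell-O(\log u)$. By Definition~\ref{def:exp}, we also have
\[
3B(\ell)=S(\ell)+3s+3\sum_{j\le\ell}f_j\le S(\ell)+3s+\ell.
\]
Therefore $2B(\ell)-S(\ell)\le2s+\frac23\ell-\frac13S(\ell)\le s+O(\log u)$. From level $J(u-1)-1$ onward, $B$ increases by only $O(\log u)$ in total and $S$ does not decrease. This covers the remaining levels.

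\paragraph{Part 4.}
For $0\le\ell\le J(u-1)$, the definition of $f_\ell$ gives $\Rev(\ell)=\ell$ exactly. For larger $\ell\le k$, let $i\ge u-1$ be the largest level with $J(i)\le\ell$. Then $i<k$, and $\ell\le J(i)+O(\log u)$ by Part 1. If $i\le u$, then $\Rev(\ell)\ge J(u-1)\ge\ell-O(\log u)$. If $i>u$, we use the identity $3\zeta_j=1+\beta_{j-1}+\zeta_j$, valid for $j>u$, to get
\begin{align*}
\Rev(\ell)&=J(u-1)+3\sum_{u<j\le i}\zeta_j\\
&=J(u-1)+(i-u)+(d_i-d_u)+\beta_u-\beta_i\\
&\ge J(i)-O(\log u)\ \ge\ \ell-O(\log u).
\end{align*}
This completes the proof of Lemma~\ref{lem:exp}. \qed

\end{document}
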